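\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Corner universality]{Corner universality for random normal matrices and planar orthogonal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scaling limit of the random normal matrix model at a corner of a hard edge. If the forbidden region has at least a right angle, the limit belongs to a new family of kernels, given explicitly by Wright functions and depending only on the angle. At a right angle the scale carries a logarithm, and at acute angles there is a second universal family. We also compute the corner limits of Christoffel--Darboux kernels of fixed planar measures. This gives exact asymptotics of the Bergman and Szeg\H{o} Christoffel functions at a corner. Finally, we show that the best constant in Szeg\H{o}'s Markov inequality at a corner has a universal limit. The proofs combine a Paley--Wiener theorem for a wedge with a construction of polynomials concentrated at the vertex.
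\end{abstract}

\maketitle

\section{Introduction}

On the real line, the local behavior of polynomial reproducing kernels is well understood even at singular points of the measure. Endpoints, jumps and power singularities produce Bessel and confluent hypergeometric kernels in place of the sine kernel; see \cite{ELW} for a general theory. In the plane, the counterpart of the sine kernel at a smooth hard edge is
\begin{equation}\label{eq:B1}
B_1(\zeta,\eta)=\int_0^1 e^{t(\zeta+\bar\eta)}\,t\,dt .
\end{equation}
It occurs for Bergman polynomials \cite{Lub} and for rotation-invariant ensembles \cite{Seo,ZS}. Cronvall and Wennman \cite{CW} recently proved that it is universal for random normal matrices at real-analytic hard edges, by a method which needs no asymptotics for orthogonal polynomials.

The simplest singularity of a planar edge is a corner, and here much less is known. For Coulomb gases, Charlier \cite{Ch} computed the equilibrium measures for holes shaped as sectors, triangles and rectangles. Charlier and Lenells \cite{CL} found the rate at which such measures vanish at a general corner. These results concern the macroscopic density and do not identify the local statistics.

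For fixed measures, exact asymptotics of Christoffel functions are known at smooth boundary points \cite{Tot}, and also at endpoints of arcs and for power weights \cite{DT}. At corners, the estimates of Varga \cite{Var} and Andrievskii \cite{And} give the order of magnitude. Stylianopoulos \cite{Sty} obtained asymptotics of Bergman polynomials in the exterior of a domain with corners, and Johansson and Viklund \cite{JV} found the contribution of the corners to the free energy. We know of no earlier result that gives the scaling limit at a general corner, or even the leading constant of the Christoffel function there. In this paper we find both, for fixed measures and for normal matrices, by adapting the strategy of \cite{CW}.

\subsection{Hard edges with corners}
We write $dA=dx\,dy/\pi$ and $\Delta=\partial\bar\partial$. Let $Q\in C^2(\C)$ be real, with $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. Its equilibrium measure has the form $d\sigma=1_S\Delta Q\,dA$, where the droplet $S=\supp\sigma$ is compact. For a suitable constant, the function
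\[
\check Q(z)=2\int\log|z-w|\,d\sigma(w)+\mathrm{const}
\]
satisfies $\check Q\le Q$, with equality on $S$; see \cite{HM}.

Let $\Omega$ be a domain in the Riemann sphere. The eigenvalues of the normal matrix model, conditioned to avoid $\Omega$, have density proportional to $\prod_{j<k}|z_j-z_k|^2\prod_j e^{-nQ(z_j)}$ on $(\C\setminus\Omega)^n$. They form a determinantal process with kernel
\begin{equation}\label{eq:Kn}
K_n(z,w)=\sum_{j=0}^{n-1}p_j(z)\overline{p_j(w)}\,e^{-\frac n2(Q(z)+Q(w))},
\end{equation}
where the $p_j$ are the orthonormal polynomials for $e^{-nQ}d\mu$ and $d\mu=1_{\C\setminus\Omega}\,dA$. If instead $Q=0$ and $\mu$ is a compactly supported measure, then \eqref{eq:Kn} is the Christoffel--Darboux kernel of $\mu$.

For $0<\alpha\le2$ we put
\[
\beta=2-\alpha,\qquad b=\alpha^\alpha\beta^\beta,\qquad
\Sigma=\{\zeta\ne0:|\arg\zeta|<\pi\alpha/2\},\qquad \W=\C\setminus\Sigma,
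\]
with $0^0=1$. Thus the wedge $\W$ has opening $\pi\beta$. Let
\[
h_\alpha(\zeta)=\re\zeta^{1/\alpha}\ \text{ on }\Sigma,\qquad h_\alpha=0\ \text{ on }\W .
\]
We say that $\Omega$ has a \emph{corner of opening $\pi\alpha$} at $0$ if, near $0$, it is the region between two Dini-smooth arcs issuing from $0$, and its tangent sector is $\Sigma$. Any position and direction can be reduced to this one by a rigid motion. We denote by $g_\Omega(z,w)$ the Green function with singularity $-\log|z-w|$, extended by zero outside $\Omega$.

\subsection{Main results}
For $0<\alpha<2$ define
\begin{equation}\label{eq:Balpha}
\begin{split}
W_\alpha(\zeta)&=\frac1{b\sqrt\beta}\sum_{k=0}^\infty\frac{\Gamma(1+\beta(k+1))}{k!\,(k+1)!}\Big(\frac\zeta b\Big)^k,\\
B_\alpha(\zeta,\eta)&=\int_0^1W_\alpha(t\zeta)\overline{W_\alpha(t\eta)}\,t\,dt .
\end{split}
\end{equation}
The function $W_\alpha$ is a generalized Wright function, entire of order $1/\alpha$. Since $W_1(\zeta)=e^\zeta$, the notation agrees with \eqref{eq:B1}.

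\begin{mainthm}[Hard corners]\label{thm:A}
Let $\Omega$ be a Lipschitz domain in the sphere with $\partial\Omega\subset S$, having a corner of opening $\pi\alpha$ at $0$, where $0<\alpha<2$. Assume that $0\in\operatorname{Int}S$ and $\Delta Q(0)>0$. If $\alpha>1/2$, the limit
\[
\kappa=\lim_{r\downarrow0}r^{-1/\alpha}\int g_\Omega(r,w)\,d\sigma(w)
\]
exists in $(0,\infty)$. Put
\[
r_n=\begin{cases}(\kappa n)^{-\alpha},&\alpha>1/2,\\
\big(\pi^{-1}\Delta Q(0)\,n\log n\big)^{-1/2},&\alpha=1/2,\\
(\Delta Q(0)\,n)^{-1/2},&\alpha<1/2.\end{cases}
\]
There are unimodular functions $c_n$ such that, locally uniformly on $\C^2$,
\[
\lim_{n\to\infty}c_n(\zeta)\overline{c_n(\eta)}\,r_n^2K_n(r_n\zeta,r_n\eta)=
\begin{cases}B_\alpha(\zeta,\eta),&\alpha\ge1/2,\\[2pt]
\displaystyle e^{-\frac12(|\zeta|^2+|\eta|^2)}\sum_{j\ge0}\pi_j(\zeta)\overline{\pi_j(\eta)},&\alpha<1/2.\end{cases}
\]
Here the $\pi_j$ are the orthonormal polynomials for $1_\W\,e^{-|\zeta|^2}dA$.
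\end{mainthm}

In particular, the rescaled eigenvalues converge to a determinantal process on $\W$ which depends only on the angle. At a vertex of a rectangular hole, for instance,
\[
K_n(0,0)\sim\tfrac19\,\Delta Q(0)\,n\log n .
\]
For acute angles we do not have a closed form for the series.

We turn to a fixed finite measure $\mu$ with compact support. Let $\Omega$ be the component containing $\infty$ of the complement of $\supp\mu$, and let $0\in\partial\Omega$. We make three assumptions.
\begin{enumerate}[label=(H\arabic*),leftmargin=1.2cm]
\item The complement of $\Omega$ has finitely many components, none of them a point. For some $0<\alpha\le2$ and $\kappa>0$,
\[
g_\Omega(z,\infty)=\kappa h_\alpha(z)+o(|z|^{1/\alpha}),\qquad z\to0 .
\]
\item For some $a>0$, the measures $r^{-2a}\mu(r\,\cdot)$ converge vaguely to a Radon measure $\nu$ as $r\downarrow0$.
\item For some $c>0$ and $d\ge2a$, we have $\mu(\D(z,t))\ge c\,t^d(|z|+t)^{2a-d}$ whenever $z\in\partial\Omega$ and $0<t\le1$.
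\end{enumerate}
The expansion in (H1) holds at a corner. It also holds if $\Omega$ has several corners at $0$, one of which is wider than the others, as at a bend of a Jordan arc; see the proof of Lemma~\ref{lem:blow}.

The measure $\nu$ is homogeneous and is carried by $\W$. Hence there is a finite measure $\lambda$ on $[-\pi\beta/2,\pi\beta/2]$ with
\[
\int\varphi\,d\nu=\int\!\!\int_0^\infty\varphi(-re^{i\theta})\,r^{2a-1}dr\,d\lambda(\theta).
\]
Put $\Lambda(\tau)=\int e^{2\tau\theta}d\lambda(\theta)$. Let $Z$ be the function on $\re v\ge0$ such that
\begin{equation}\label{eq:Z}
|Z(-i\tau)|^2\Lambda(\tau)=1\quad(\tau\in\R),\qquad Z(v)/\Gamma(1+\beta v)\ \text{ is outer}.
\end{equation}
It exists (Section~\ref{s:PW}) and is unique up to a unimodular constant. Define
\begin{equation}\label{eq:E}
E(\zeta)=\sum_{k=0}^\infty\frac{b^{-a-k}Z(a+k)}{k!\,\Gamma(2a+k)}\,\zeta^k,\qquad
K_\nu(\zeta,\eta)=\int_0^1E(t\zeta)\overline{E(t\eta)}\,t^{2a-1}dt .
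\end{equation}

\begin{mainthm}[Fixed measures]\label{thm:B}
Assume \textup{(H1)--(H3)} and put $r_n=(\kappa n)^{-\alpha}$. Then, locally uniformly on $\C^2$,
\[
\lim_{n\to\infty}r_n^{2a}K_n(r_n\zeta,r_n\eta)=K_\nu(\zeta,\eta).
\]
\end{mainthm}

The two classical cases follow from the reflection formula for $\Gamma$. For $d\nu=1_\W\,dA$ we have
\begin{equation}\label{eq:area}
a=1,\qquad\Lambda(\tau)=\frac{\sinh\pi\beta\tau}{\pi\tau},\qquad Z(v)=\frac{\Gamma(1+\beta v)}{\sqrt\beta},\qquad K_\nu=B_\alpha .
\end{equation}
For arc length on the two sides of $\W$ we have
\[
a=\tfrac12,\qquad\Lambda(\tau)=2\cosh\pi\beta\tau,\qquad Z(v)=\frac{\Gamma(\frac12+\beta v)}{\sqrt{2\pi}} .
\]
When $\beta=1$ the latter gives the sine kernel, up to an exponential factor. When $\beta=0$ the function $Z$ is constant, and \eqref{eq:E} is a form of the Bessel kernel of order $2a-1$. Evaluating at the vertex, we obtain the asymptotics of the Christoffel function $1/K_n(0,0)$.

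\begin{cor}
Let $G$ be a bounded Lipschitz Jordan domain whose exterior has a corner of opening $\pi\alpha$ at $0$, and let $w$ be positive and continuous on $\overline G$. Then
\begin{align*}
K_n(0,0)&\sim\frac{\Gamma(1+\beta)^2}{2\pi\beta\,b^2\,w(0)}\,(\kappa n)^{2\alpha}&&\text{for }d\mu=w\,dx\,dy\text{ on }G,\\
K_n(0,0)&\sim\frac{\Gamma(\frac{1+\beta}2)^2}{2\pi b\,w(0)}\,(\kappa n)^{\alpha}&&\text{for }d\mu=w\,|dz|\text{ on }\partial G.
\end{align*}
\end{cor}

For Lebesgue measure on a square $G$, this reads $K_n(0,0)\sim n^3/(12\operatorname{cap}(G)^2)$.

The construction also works in the uniform norm. Szeg\H{o} \cite{Sz} showed that the derivative of a bounded polynomial of degree $n$ at a corner is $O(n^\alpha)$, and that this order is attained. Asymptotically sharp constants are known at smooth points \cite{NT} and at endpoints of arcs \cite{TotM}.

\begin{mainthm}[Markov constants]\label{thm:C}
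Let $\Omega\ni\infty$ be a domain satisfying \textup{(H1)}. Then
\[
\lim_{n\to\infty}(\kappa n)^{-\alpha}\sup_{\deg p<n}\frac{|p'(0)|}{\max_{\C\setminus\Omega}|p|}
=\sup\big\{|f'(0)|:\ f\text{ entire},\ |f|\le e^{h_\alpha}\big\}.
\]
\end{mainthm}

\subsection{Outline of the method}
As in \cite{CW}, we regard the diagonal of the kernel as the value of an extremal problem and bound it from both sides.

\smallskip
\noindent{\bf Step 1.} (Spectral embedding)\; Potential theory shows that limits of rescaled polynomials of unit norm lie in $L^2(\nu)$ and grow at most like $e^{h_\alpha}$, up to a power. Compactness arguments of this kind go back to \cite{LL,AKM}. The observation of \cite{CW} is that such a growth bound restricts a Fourier spectrum, and that this gives the sharp upper bound for the kernel.

A wedge has no translations, so we use dilations and the Mellin transform. The limit functions turn out to be superpositions of $E(t\zeta)$ with $0<t<1$. Representations of this type with Mittag-Leffler kernels are due to Djrbashian \cite{Dj}. To compute a reproducing kernel we need an isometric one, and the factorization \eqref{eq:Z} provides it.

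\smallskip
\noindent{\bf Step 2.} (Peak polynomials)\; The trial functions in \cite{CW} come from an inverse balayage across an analytic curve, which is not available at a corner. We take a rapidly decaying element of the limit space, cut it off, and correct it by H\"ormander's theorem. To keep the correction near the vertex, we subtract from the equilibrium potential the potential of a few point charges swept onto $\partial\Omega$. If the charges are many microscopic units from the vertex, the resulting weight is still subharmonic.

\section{Convergence of the rescaled kernels}

We treat both settings together. In the \emph{matrix case} (Theorem~\ref{thm:A}) put
\[
U(z)=\int g_\Omega(z,w)\,d\sigma(w),\qquad X=S\setminus\Omega,\qquad a=1 .
\]
In the \emph{fixed case} (Theorems~\ref{thm:B} and~\ref{thm:C}) put
\[
Q=\check Q=0,\qquad U=g_\Omega(\cdot,\infty),\qquad X=\partial\Omega .
\]
In both cases $U$ is continuous and nonnegative on $\C$, superharmonic in $\Omega$, and zero off $\Omega$. Consequently
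\[
V=\tfrac12\check Q+U
\]
is subharmonic on $\C$: it is harmonic in $\Omega\cap\C$, and it satisfies the sub-mean value inequality at all other points. It is harmonic off the compact set $X\supset\partial\Omega$, and $V=\log|z|+O(1)$ at infinity. Moreover $2V\le Q$ on $\supp\mu$.

The inequality in (H3) holds for all $z\in X$. In the matrix case this follows from the Lipschitz condition, with $d=2$. In both cases we also have $\mu(\D(0,s))\le Cs^{2a}$ for all $s>0$.

Let $P(z)=\frac12Q(0)+\partial Q(0)z+\frac12\partial^2Q(0)z^2$. The rescaled objects are
\begin{gather*}
\Omega_n=r_n^{-1}\Omega,\qquad \mu_n=r_n^{-2a}\mu(r_n\,\cdot),\qquad u_n(\zeta)=nU(r_n\zeta),\\
q_n(\zeta)=n(Q-2\re P)(r_n\zeta),\qquad H_n(\zeta)=n(V-\re P)(r_n\zeta).
\end{gather*}
Let $\mathcal P_n$ be the space of functions $(pe^{-nP})(r_n\zeta)$ with $\deg p<n$, normed by
\[
\|f\|_n^2=\int|f|^2e^{-q_n}d\mu_n,
\]
and let $k_n$ be its reproducing kernel. With $c_n(\zeta)=e^{-in\im P(r_n\zeta)}$ we have
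\begin{equation}\label{eq:cocycle}
c_n(\zeta)\overline{c_n(\eta)}\,r_n^{2a}K_n(r_n\zeta,r_n\eta)=k_n(\zeta,\eta)\,e^{-\frac12(q_n(\zeta)+q_n(\eta))}.
\end{equation}

The matrix case with $\alpha<1/2$ will be called the \emph{Gaussian regime}. There we put
\[
q(\zeta)=|\zeta|^2,\qquad u(\zeta)=\frac12\Big(\frac{\re\zeta^2}{\cos\pi\alpha}-|\zeta|^2\Big)1_\Sigma(\zeta).
\]
In all other cases we put $q=0$ and $u=h_\alpha$. Thus $u$ is always positive on $\Sigma$ and homogeneous of positive degree. Finally, let
\[
H=\tfrac12q+u,\qquad\|f\|^2=\int|f|^2e^{-q}\,d\nu,
\]
where $d\nu=1_\W\,dA$ in the matrix case. Note that $\mu_n\to\nu$ vaguely. Throughout, $n$ is large and constants do not depend on $n$.

\subsection{Potentials near the vertex}
We will use the estimate
\begin{equation}\label{eq:koebe}
g_\Omega(z,w)\le C+\log^+\frac{|w|}{|z-w|},\qquad z,w\in\Omega\text{ near }0 .
\end{equation}
For a simply connected plane domain omitting $0$, Koebe's theorems give
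\[
|z-w|\le\frac{4|w|s}{(1-s)^2},\qquad s=e^{-g_\Omega(z,w)},
\]
which implies \eqref{eq:koebe}. In general $\Omega$ omits a continuum containing $0$ and some $z_1\in\C\setminus\{0\}$. The map $z\mapsto z/(1-z/z_1)$ and monotonicity of the Green function reduce us to the previous case.

The three regimes in the next lemma correspond to those found for the balayage measure in \cite{CL}.

\begin{lem}\label{lem:blow}
The limit $\kappa$ in Theorem~\ref{thm:A} exists in $(0,\infty)$. In all cases $u_n\to u$, $q_n\to q$ and $H_n\to H$ locally uniformly. There is $B_0>0$ such that $u_n(\zeta)\le C(1+|\zeta|)^{B_0}$ on $\C$.
\end{lem}

\begin{proof}
Let $\Omega_0$ be the part of a corner lying in a small disc about $0$. A conformal map of a half-plane onto a domain with a Dini-smooth corner of opening $\pi\alpha$ is, at the preimage of the vertex, asymptotic to a nonzero multiple of the $\alpha$-th power \cite[Theorem~3.9]{Pom}. So there is a conformal map $\phi$ of $\Omega_0$ onto the right half-plane with $\phi(z)\sim z^{1/\alpha}$ as $z\to0$.

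By reflection, a nonnegative harmonic function in $\Omega_0$ which vanishes on the two arcs equals $\kappa_1\re\phi+O(|\phi|^2)$ near $0$. Here $\kappa_1>0$ unless the function is zero. Applied to $g_\Omega(\cdot,\infty)$ in each corner at $0$, this justifies the comments following (H3).

In the fixed case the lemma is immediate from (H1). In the matrix case we apply the preceding remark to $U-U_0$, where
\[
U_0(z)=\int_{\Omega_0}g_0(z,w)\,d\sigma(w),\qquad g_0(z,w)=\log\bigg|\frac{\phi(z)+\overline{\phi(w)}}{\phi(z)-\phi(w)}\bigg|\le g_\Omega(z,w).
\]
Fix a large $\ell$. By \eqref{eq:koebe}, the region $|w|\le\ell|z|$ contributes $O_\ell(|z|^2)$ to $U_0(z)$. For $|w|>\ell|z|$ we have
\[
g_0(z,w)=2\re\phi(z)\,\re\frac1{\phi(w)}+O\big(\ell^{-1/\alpha}|z/w|^{1/\alpha}\big).
\]
We let $z\to0$ and then $\ell\to\infty$.

If $\alpha>1/2$, then $|w|^{-1/\alpha}$ is integrable. We obtain
\[
U(z)=\kappa h_\alpha(z)+o(|z|^{1/\alpha}),\qquad\kappa=\kappa_1+2\int_{\Omega_0}\re\frac1\phi\,d\sigma>0 .
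\]

If $\alpha=1/2$, the integral of $\re(1/\phi)\,d\sigma$ over $|w|>\ell|z|$ is asymptotic to $\pi^{-1}\Delta Q(0)\log(1/|z|)$, because $\int_{-\pi/4}^{\pi/4}\cos2\theta\,d\theta=1$. Hence
\[
U(z)=\frac2\pi\,\Delta Q(0)\log\frac1{|z|}\,\big(h_{1/2}(z)+o(|z|^2)\big).
\]

If $\alpha<1/2$, then $U-U_0=o(|z|^2)$, and the region $|w|>\ell|z|$ contributes $O(\ell^{2-1/\alpha}|z|^2)$. In the remaining region we rescale. The rescaled $g_0$ converges to $g_\Sigma$, and it is uniformly integrable by \eqref{eq:koebe}. Therefore
\[
r^{-2}U(r\zeta)\to\Delta Q(0)\int_\Sigma g_\Sigma(\zeta,w)\,dA(w)
\]
locally uniformly as $r\downarrow0$. The integral equals $u(\zeta)$. Indeed, their difference is harmonic in $\Sigma$, zero on $\partial\Sigma$ and homogeneous of degree $2<1/\alpha$, so it vanishes.

In each case the definition of $r_n$ gives $u_n\to u$. Since $U$ is bounded, the same asymptotics give the polynomial bound. Taylor's formula gives $q_n\to q$. Finally, $H_n=q_n/2+u_n$ on any given compact set for large $n$, because $\check Q=Q$ near $0$.
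\end{proof}

\begin{lem}\label{lem:flat}
Put $B=2B_0$ and $\rho(\zeta)=(2+|\zeta|)^{-B}$. On every disc $\D(\zeta_0,\rho(\zeta_0))$, the function $H_n$ differs from a harmonic function by at most a constant independent of $\zeta_0$.
\end{lem}

\begin{proof}
The Laplacian of $H_n-u_n$ is uniformly bounded on $\C$, and so is that of $u_n$ off $\partial\Omega_n$. In the matrix case this holds because $nr_n^2\le C$, and in the fixed case both vanish. It therefore suffices to bound $u_n$ on the disc when the disc contains a point $\zeta_1\in\partial\Omega_n$.

For large $C_1$, the function $u_n+C_1(|\zeta-\zeta_1|^2-1)$ is subharmonic in $\Omega_n\cap\D(\zeta_1,1)$. It is at most $C(2+|\zeta_0|)^{B_0}$ there, and it is nonpositive on $\partial\Omega_n\cap\D(\zeta_1,1)$. The complement of $\Omega_n$ contains a continuum joining $\zeta_1$ to $\partial\D(\zeta_1,1)$. By Beurling's projection theorem, the harmonic measure of this circle at $\zeta$ is $O(|\zeta-\zeta_1|^{1/2})$. Thus
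\[
u_n\le C_1+C(2+|\zeta_0|)^{B_0}\rho(\zeta_0)^{1/2}\le C
\]
on the disc.
\end{proof}

For $R\ge1$, the logarithmic potential of a unit charge at $R$ swept onto $\partial\Omega_n$ is, up to sign and a constant,
\[
L_{n,R}(\zeta)=\log|1-\zeta/R|+g_{\Omega_n}(\zeta,R).
\]
It is continuous on $\C$ and harmonic off $\partial\Omega_n$.

\begin{lem}\label{lem:sweep}
There is a constant $C$, independent of $R$, such that
\begin{equation}\label{eq:L}
\big|L_{n,R}(\zeta)-\log(1+|\zeta|/R)\big|\le C,\qquad\zeta\in\C,\ n\ge n(R).
\end{equation}
For each $M>0$, the function $H_n-ML_{n,R}$ is subharmonic on $\C$ if $R\ge R(M)$ and $n\ge n(R)$.
\end{lem}

\begin{proof}
Choose $\delta>0$ with $\overline{\D}(1,\delta)\subset\Sigma$. Since $u_n\to u$, the disc $D=\overline\D(R,\delta R)$ lies in $\Omega_n$ for large $n$. Write $g=g_{\Omega_n}(\cdot,R)$. Comparison with the Green function of $D$, together with \eqref{eq:koebe}, gives $g=-\log|1-\zeta/R|+O(1)$ on $D$. By the maximum principle, $0\le g\le C$ outside $D$. This proves \eqref{eq:L}.

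The minimum of $u$ on $\partial D$ tends to infinity with $R$. So for large $R$ and $n\ge n(R)$ we have $u_n\ge Mg$ on $\partial D$. The function $u_n-Mg$ is superharmonic in $\Omega_n\setminus D$ and vanishes off $\Omega_n$. Hence it is nonnegative outside $D$. Now write
\[
H_n-ML_{n,R}=\big(H_n-u_n-M\log|1-\zeta/R|\big)+(u_n-Mg).
\]
Near a point of $\C\setminus\Omega_n$ the first term is subharmonic, and the second is nonnegative and vanishes at that point. The local sub-mean value inequality follows there. In $\Omega_n\cap\C$ the function is harmonic.
\end{proof}

\subsection{Limit functions and the upper bound}
Let $\A$ be the space of entire functions $f$ such that
\[
\|f\|<\infty\quad\text{and}\quad|f(\zeta)|\le C(1+|\zeta|)^Ne^{H(\zeta)}\ \text{ for some }C,N .
\]
The proof of the next lemma is a scale-invariant form of the usual argument from a lower bound on the mass of discs, cf.\ \cite[Chapter~4]{ST}.

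\begin{lem}\label{lem:apriori}
There are constants $C$ and $N$ such that
\[
|f(\zeta)|\le C\|f\|_n(1+|\zeta|)^Ne^{H_n(\zeta)},\qquad f\in\mathcal P_n,\ \zeta\in\C .
\]
\end{lem}

\begin{proof}
Take $N=(B+1)d/2$ and $f\ne0$. The function
\[
\Phi=\log|f|-H_n-NL_{n,1}
\]
is upper semicontinuous, subharmonic off $r_n^{-1}X$, and tends to $-\infty$ at infinity. So it attains its maximum at a point $\zeta_0\in r_n^{-1}X$.

Put $\rho=\rho(\zeta_0)$. By Lemma~\ref{lem:flat}, $H_n=\re\Theta+O(1)$ on $\D(\zeta_0,\rho)$ for some holomorphic $\Theta$. By maximality and \eqref{eq:L}, $|fe^{-\Theta}|$ is bounded on this disc by a constant times its value at $\zeta_0$. By Cauchy's estimate, it is at least half of that value on $\D(\zeta_0,c\rho)$, for a fixed $c>0$.

Next, $q_n-2H_n\le n(Q-\check Q)(r_n\,\cdot)$. The right side is nonnegative, vanishes at $\zeta_0$, and has bounded Laplacian on $\D(\zeta_0,2)$. By Harnack's inequality it is bounded on $\D(\zeta_0,1)$. Finally, (H3) gives $\mu_n(\D(\zeta_0,c\rho))\gtrsim(1+|\zeta_0|)^{-(B+1)d}$. Altogether,
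\[
\|f\|_n^2\gtrsim e^{2\Phi(\zeta_0)}(1+|\zeta_0|)^{2N}\mu_n(\D(\zeta_0,c\rho))\gtrsim e^{2\Phi(\zeta_0)} .
\]
Since $\Phi\le\Phi(\zeta_0)$, the lemma follows from \eqref{eq:L}.
\end{proof}

\begin{cor}\label{cor:upper}
The kernels $k_n$ are locally uniformly bounded, and
\[
\limsup_{n\to\infty}k_n(\zeta,\zeta)\le\sup_{f\in\A\setminus\{0\}}\frac{|f(\zeta)|^2}{\|f\|^2}.
\]
\end{cor}

\begin{proof}
Choose $f_n\in\mathcal P_n$ with $\|f_n\|_n=1$ and $|f_n(\zeta)|^2=k_n(\zeta,\zeta)$. Lemma~\ref{lem:apriori} and the Cauchy--Schwarz inequality give the first claim. The lemma also shows that $(f_n)$ is a normal family whose limit points $f$ obey the growth condition of $\A$. Since $\mu_n\to\nu$ vaguely and $q_n\to q$, we have $\|f\|\le1$.
\end{proof}

\subsection{Peak polynomials and the lower bound}
Let $\A_M$ be the set of entire functions $F$ with
\[
|F(\zeta)|\le C(1+|\zeta|)^{-M}e^{H(\zeta)}\ \text{ for some }C .
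\]
Since $2H=q$ on $\W$, we have $\A_M\subset\A$ for $M>a$.

\begin{lem}\label{lem:peak}
Let $M>B+2$ and $F\in\A_M$. There are $f_n\in\mathcal P_n$ such that $f_n\to F$ locally uniformly and
\begin{equation}\label{eq:peak}
|f_n(\zeta)|\le C(1+|\zeta|)^{B+2-M}e^{H_n(\zeta)},\qquad\zeta\in\C .
\end{equation}
This does not use \textup{(H2)} or \textup{(H3)}.
\end{lem}

\begin{proof}
We use H\"ormander's theorem \cite[Theorem~4.4.2]{Hor} in the following rescaled form. If $\psi$ is subharmonic on $\C$ and $\omega\in L^2(e^{-2\psi}dA)$, then $\bar\partial y=\omega$ has a solution with
\[
\int|y|^2e^{-2\psi}(1+|\zeta/R|^2)^{-2}dA\le R^2\int|\omega|^2e^{-2\psi}dA .
\]
Let $\chi_R$ be a smooth cut-off which equals $1$ on $\D(0,R)$, vanishes off $\D(0,2R)$, and has gradient $O(1/R)$. For large $R$ and $n\ge n(R)$, Lemma~\ref{lem:sweep} allows us to take
\[
\psi=H_n-ML_{n,R},\qquad\omega=F\,\bar\partial\chi_R .
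\]
We may assume that $|H_n-H|\le1$ on $\D(0,2R)$. The right side of H\"ormander's inequality is then $O(R^{2-2M})$. By \eqref{eq:L} and the inequality $1+|\zeta|\le R(1+|\zeta|/R)$,
\begin{equation}\label{eq:dbar}
\int|y|^2e^{-2H_n}(1+|\zeta|)^{2M-4}dA\le CR^{-2}.
\end{equation}
The same integral with $\chi_RF$ in place of $y$ is bounded independently of $R$. So the entire function $f_n=\chi_RF-y$ satisfies
\begin{equation}\label{eq:L2}
\int|f_n|^2e^{-2H_n}(1+|\zeta|)^{2M-4}dA\le C .
\end{equation}

Write $f_n(\zeta)=(pe^{-nP})(r_n\zeta)$ with $p$ entire. Since $V=\log|z|+O(1)$, the function $|p|^2|z|^{-2n}$ is integrable at infinity. Hence $p$ is a polynomial of degree less than $n$.

Now let $R=R_n$ tend to infinity slowly enough that $n\ge n(R_n)$. The function $y$ is holomorphic in $\D(0,R_n)$, so \eqref{eq:dbar} gives $f_n\to F$ locally uniformly. The bound \eqref{eq:peak} follows from \eqref{eq:L2}, Lemma~\ref{lem:flat} and the sub-mean value inequality on $\D(\zeta,\rho(\zeta))$.
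\end{proof}

We need one rapidly decaying function. The next lemma is proved in Section~\ref{s:PW}, independently of the present section.

\begin{lem}\label{lem:mult}
For $0<\alpha\le2$ and every positive integer $M$, there is an entire function $m$ with $m(0)=1$ and $|m(\zeta)|\le C(1+|\zeta|)^{-M}e^{h_\alpha(\zeta)}$.
\end{lem}

\begin{lem}\label{lem:dense}
For every $M>a$, each $f\in\A$ is a limit of elements of $\A_M$, both in norm and locally uniformly.
\end{lem}

\begin{proof}
Put $f_t(\zeta)=f(t\zeta)$ for $0<t<1$. By homogeneity,
\[
\|f_t\|^2=t^{-2a}\int|f|^2e^{-q/t^2}d\nu\to\|f\|^2,\qquad t\uparrow1 .
\]
Since also $f_t\to f$ locally uniformly, we have $f_t\to f$ in norm. In the Gaussian regime $H(t\zeta)=t^2H(\zeta)$ and $H\ge|\zeta|^2/2$, so $f_t\in\A_M$.

Otherwise $H=h_\alpha$. Take $m$ from Lemma~\ref{lem:mult} with a sufficiently large exponent. Then $f_t(\zeta)m(\varepsilon\zeta)$ lies in $\A_M$ when $t^{1/\alpha}+\varepsilon^{1/\alpha}\le1$. As $\varepsilon\to0$ it tends to $f_t$ locally uniformly, and also in norm because $m$ is bounded on $\W$.
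\end{proof}

\begin{thm}\label{thm:conv}
The kernels $k_n$ converge locally uniformly to a kernel $k$, entire in $\zeta$ and $\bar\eta$, which is determined by
\begin{equation}\label{eq:extremal}
k(\zeta,\zeta)=\sup_{f\in\A\setminus\{0\}}\frac{|f(\zeta)|^2}{\|f\|^2}.
\end{equation}
\end{thm}

\begin{proof}
Let $M>B+2+a$ and $0\ne F\in\A_M$, and take $f_n$ from Lemma~\ref{lem:peak}. Recall that $2H_n\le q_n$ on $\supp\mu_n$ and that $\mu_n(\D(0,s))\le Cs^{2a}$. By \eqref{eq:peak}, the integrals defining $\|f_n\|_n^2$ have uniformly small tails. Hence $\|f_n\|_n\to\|F\|$, and
\[
\liminf_{n\to\infty}k_n(\zeta,\zeta)\ge\lim_{n\to\infty}\frac{|f_n(\zeta)|^2}{\|f_n\|_n^2}=\frac{|F(\zeta)|^2}{\|F\|^2}.
\]
By Lemma~\ref{lem:dense} and Corollary~\ref{cor:upper}, $k_n(\zeta,\zeta)$ converges to the right side of \eqref{eq:extremal}. The $k_n$ form a normal family, and each limit point is determined by its diagonal. So the whole sequence converges.
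\end{proof}

\section{The limiting kernels}

\subsection{A Paley--Wiener theorem for the wedge}\label{s:PW}
In this subsection $q=0$ and $H=h_\alpha$.

We first check that $Z$ exists. The function $h_\alpha=\lim u_n$ is not harmonic near any point of $\partial\Sigma$, so each such point is a limit of points of $\partial\Omega_n$. By (H3), $\lambda$ therefore gives mass at least $ct^d$ to the $t$-neighborhood of each endpoint $\pm\pi\beta/2$, for small $t$. It follows that
\[
c(1+|\tau|)^{-d}e^{\pi\beta|\tau|}\le\Lambda(\tau)\le Ce^{\pi\beta|\tau|}.
\]
Thus $\log\big(\Lambda(\tau)|\Gamma(1+i\beta\tau)|^2\big)$ is smooth and $O(\log(2+|\tau|))$. So the outer function in \eqref{eq:Z} exists and is continuous and zero-free on $\re v\ge0$. Both it and its reciprocal grow at most polynomially.

Put
\[
T(v)=\frac{b^{-v}Z(v)}{\Gamma(1-a+v)\,\Gamma(a+v)},\qquad\text{so that}\qquad E(\zeta)=\sum_{k\ge0}T(a+k)\zeta^k .
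\]
Since $\alpha+\beta=2$ and $b=\alpha^\alpha\beta^\beta$, Stirling's formula gives
\begin{equation}\label{eq:T}
|v|^{-C}\le|T(v)\,\Gamma(1+\alpha v)|\le|v|^C,\qquad\re v\ge0,\ |v|\text{ large}.
\end{equation}
In particular $E$ is entire.

We will consider pairs of functions $\mathcal M$ and $\psi$ related by
\begin{equation}\label{eq:M}
\mathcal M(s)=\frac{\pi}{\sin\pi s}\,T(a-s)\psi(a-s)=\frac{\Gamma(s)}{\Gamma(2a-s)}\,b^{s-a}Z(a-s)\psi(a-s).
\end{equation}
The quotient of gamma functions is unimodular on $\re s=a$. Hence, by \eqref{eq:Z},
\begin{equation}\label{eq:iso}
|\mathcal M(a+i\tau)|^2\Lambda(\tau)=|\psi(-i\tau)|^2 .
\end{equation}
For $G\in L^2((0,1),dt/t)$ define
\[
\mathcal E[G](\zeta)=\int_0^1E(t\zeta)\,t^aG(t)\,\frac{dt}t,\qquad\psi_G(v)=\int_0^1t^vG(t)\,\frac{dt}t .
\]
The Taylor coefficients of $\mathcal E[G]$ are $T(a+k)\psi_G(a+k)$. Below we pass between Taylor coefficients and Mellin transforms as in Ramanujan's master theorem.

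\begin{thm}\label{thm:PW}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=1cm]
\item If $G\in C_c^\infty(0,1)$, then $\mathcal E[G]\in\A$ and $\|\mathcal E[G]\|=\|G\|_{L^2(dt/t)}$.
\item If $f\in\A_M$ with $M>a$, then $f=\mathcal E[G]$ for some $G$ with $\|G\|_{L^2(dt/t)}=\|f\|$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Put $f=\mathcal E[G]$ and $\psi=\psi_G$. Then $\psi$ decays faster than any power in $\re v\ge0$. Define $\mathcal M$ on $\re s\le a$ by \eqref{eq:M}. Its only singularities are simple poles at $s=-k$, $k\ge0$, with residues $(-1)^kT(a+k)\psi(a+k)$.

We use \eqref{eq:T} and the inequality $|\Gamma(x+iy)|\ge\Gamma(x)e^{-\pi|y|/2}$, valid for $x\ge1/2$ \cite[(5.6.7)]{NIST}. At any fixed distance from the poles they give
\[
|\mathcal M(s)|\le\frac{C\,e^{-\pi\beta|\im s|/2}}{(1+|s|)^2\,\Gamma(1+\alpha(a-\re s))}.
\]
Moving the line of integration to the left and summing residues, we find that
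\[
f(-re^{i\theta})=\frac1{2\pi i}\int_{\re s=a}\mathcal M(s)\,r^{-s}e^{-i\theta s}\,ds,\qquad r>0,\ |\theta|\le\pi\beta/2 .
\]
In particular $|f(\zeta)|\le C|\zeta|^{-a}$ on $\W$. Plancherel's theorem on each ray and \eqref{eq:iso} give
\[
\|f\|^2=\frac1{2\pi}\int_\R|\mathcal M(a+i\tau)|^2\Lambda(\tau)\,d\tau=\frac1{2\pi}\int_\R|\psi(-i\tau)|^2d\tau=\int_0^1|G|^2\frac{dt}t .
\]

The $k$-th Taylor coefficient of $f$ is $O(1/\Gamma(1+\alpha(a+k)))$, so $|f(\zeta)|\le C\exp(|\zeta|^{1/\alpha})$. Thus $f(w^\alpha)e^{-w}$ has exponential type in $\re w\ge0$, and it is bounded on the imaginary axis and on the positive axis. By the Phragm\'en--Lindel\"of principle it is bounded. Hence $|f|\le Ce^{h_\alpha}$.

\smallskip
(ii) For $0<\re s<M$ let $\mathcal M(s)=\int_0^\infty f(-r)r^{s-1}dr$. Rotating the ray within $\W$ gives
\[
\int_0^\infty f(-re^{i\theta})\,r^{s-1}dr=e^{-i\theta s}\mathcal M(s),\qquad|\theta|\le\pi\beta/2 .
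\]
The left side is uniformly bounded on $\re s=a$. Therefore $|\mathcal M(a+i\tau)|^2\Lambda(\tau)$ is bounded, and by Plancherel's theorem its integral is $2\pi\|f\|^2$.

For $x>0$ let $\gamma_x$ be the image of the line $\re w=x$, oriented upwards, under $w\mapsto w^\alpha$. For $\re\xi>-M$ put
\[
\varphi(\xi)=\frac1{2\pi i}\int_{\gamma_x}f(\zeta)\,\zeta^{-\xi-1}d\zeta=\frac{\alpha}{2\pi i}\int_{\re w=x}f(w^\alpha)\,w^{-\alpha\xi-1}dw .
\]
On the side of $\gamma_x$ containing $\W$ we have $|f|\le Ce^x(1+|\zeta|)^{-M}$. So $\gamma_x$ can be deformed to a Hankel contour around the negative axis. This shows that $\varphi$ is holomorphic and independent of $x$, and that $\varphi(k)$ is the $k$-th Taylor coefficient of $f$. Collapsing the contour onto the axis gives
\[
\varphi(-s)=\frac{\sin\pi s}{\pi}\,\mathcal M(s),\qquad0<\re s<M .
\]

Define $\psi(v)=\varphi(v-a)/T(v)$ for $\re v\ge0$, so that \eqref{eq:M} holds for $0<\re s\le a$. The function $T$ has no zeros with $\re v>a-1$. The last expression in \eqref{eq:M} shows that $\psi$ has no poles with $\re v<a$. Hence $\psi$ is holomorphic in the right half-plane and continuous in its closure. By \eqref{eq:iso}, it is bounded and square integrable on the imaginary axis.

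For $x\ge1$ and $\re v\ge0$, the integral over $\re w=x$ yields
\[
|\varphi(v-a)|\le C\,e^{x+\pi\alpha|\im v|/2}\,x^{-\alpha\re v}.
\]
Choose $x=\alpha|v|$. By \eqref{eq:T} and Stirling's formula, for large $|v|$,
\[
|\psi(v)|\le|v|^C\exp\Big(\alpha(|v|-\re v)+\frac{\pi\alpha}2|\im v|\Big).
\]
So $\psi$ has exponential type and grows at most polynomially on the positive axis. By the Phragm\'en--Lindel\"of principle it is bounded. Having square integrable boundary values, it belongs to the Hardy space $H^2$ of the half-plane.

The classical Paley--Wiener theorem now gives $\psi=\psi_G$ for some $G\in L^2((0,1),dt/t)$, and $\|G\|_{L^2(dt/t)}=\|f\|$ by \eqref{eq:iso}. The functions $f$ and $\mathcal E[G]$ have the same Taylor coefficients $T(a+k)\psi(a+k)$, so they coincide.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mult}]
The pointwise estimates in the proof of (i) use only \eqref{eq:T}, and not the measure $\nu$. We apply them with $a=M$, $Z(v)=\Gamma(1+\beta v)$ and a nonzero $G\ge0$. The resulting $f$ has $f(0)=T(M)\psi_G(M)>0$. The function $\zeta^Mf(\zeta)$ is bounded on $\W$, and its $k$-th Taylor coefficient is $O(1/\Gamma(1+\alpha k))$. As in (i), it is $O(e^{h_\alpha})$. Take $m=f/f(0)$.
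\end{proof}

\subsection{Acute corners}

\begin{lem}\label{lem:acute}
In the Gaussian regime, the polynomials are dense in $\A$.
\end{lem}

\begin{proof}
Polynomials belong to $\A$ because $H\ge0$. Let $f\in\A$ and $t_0\in[0,1)$. The function $H$ is continuous, homogeneous of degree two, and equal to $|\zeta|^2/2$ on $\W$. So there is $\varepsilon>0$ such that $2H(t\zeta)\le(1-\varepsilon)|\zeta|^2$ for $\zeta\in\W$ and all complex $t$ near $t_0$. Hence $t\mapsto f_t=f(t\,\cdot)$ is holomorphic near $[0,1)$, with values in $L^2(e^{-q}\nu)$.

Its derivatives at $t=0$ are monomials. If $y\in L^2(e^{-q}\nu)$ is orthogonal to all polynomials, then $\langle f_t,y\rangle$ vanishes to infinite order at $0$, and therefore on $[0,1)$. We saw in Lemma~\ref{lem:dense} that $f_t\to f$ in norm as $t\uparrow1$. Thus $\langle f,y\rangle=0$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}
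By \eqref{eq:cocycle}, Lemma~\ref{lem:blow} and Theorem~\ref{thm:conv}, it remains to identify $k$.

Suppose first that $q=0$. By Theorem~\ref{thm:PW}(ii) and the Cauchy--Schwarz inequality,
\[
|f(\zeta)|^2\le K_\nu(\zeta,\zeta)\,\|f\|^2
\]
for $f\in\A_M$ with $M>a$. By Lemma~\ref{lem:dense} this extends to $\A$. The constant is optimal by Theorem~\ref{thm:PW}(i), since $t^a\overline{E(t\zeta)}$ can be approximated in $L^2((0,1),dt/t)$ by functions in $C_c^\infty(0,1)$. So $k=K_\nu$ on the diagonal, and hence everywhere. This proves Theorem~\ref{thm:B}. In view of \eqref{eq:area}, it also proves Theorem~\ref{thm:A} for $\alpha\ge1/2$.

In the Gaussian regime, the supremum in \eqref{eq:extremal} is finite, so point evaluations are continuous on $\A$. By Lemma~\ref{lem:acute} the supremum may be taken over polynomials, and therefore $k(\zeta,\zeta)=\sum_j|\pi_j(\zeta)|^2$. This sum is locally bounded. Hence $\sum_j\pi_j(\zeta)\overline{\pi_j(\eta)}$ converges locally uniformly and equals $k(\zeta,\eta)$. \qed

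\subsection{Proof of Theorem~\ref{thm:C}}
Let $\deg p_n<n$ and $|p_n|\le1$ on $\C\setminus\Omega$. By the Bernstein--Walsh inequality, $|p_n(r_n\zeta)|\le e^{u_n(\zeta)}$. So these functions form a normal family, and each limit point is bounded by $e^{h_\alpha}$. This gives the upper bound.

Conversely, let $f$ be entire with $|f|\le e^{h_\alpha}$. Take $m$ from Lemma~\ref{lem:mult} with $M>B+2$. For $0<t<1$, a positive integer $J$ and small $\varepsilon>0$, the function
\[
F(\zeta)=f(t\zeta)\,\frac1J\sum_{j=1}^Jm(\varepsilon^j\zeta)
\]
belongs to $\A_M$. On $\W$ we have $|m(\zeta)|\le1+C\min(|\zeta|,|\zeta|^{-1})$. Summing two geometric series gives $|F|\le1+C/J$ on $\W$, with $C$ independent of $J$ and of $\varepsilon\le1/2$.

Let $f_n$ be given by Lemma~\ref{lem:peak}; here these are polynomials of degree less than $n$. On $\C\setminus\Omega_n$ we have $H_n=0$, so by \eqref{eq:peak} the $f_n$ are uniformly small there for large $|\zeta|$. On bounded sets $f_n\to F$ uniformly, and the sets $\C\setminus\Omega_n$ accumulate only on $\W$. Therefore
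\[
\limsup_{n\to\infty}\max_{\C\setminus\Omega_n}|f_n|\le1+C/J,\qquad f_n'(0)\to tf'(0)+O(\varepsilon).
\]
Letting $\varepsilon\to0$, $J\to\infty$ and $t\uparrow1$ gives the lower bound. \qed

\begin{thebibliography}{99}
\bibitem{AKM} Y. Ameur, N.-G. Kang and N. Makarov, \emph{Rescaling Ward identities in the random normal matrix model}, Constr. Approx. 50 (2019).
\bibitem{And} V. Andrievskii, \emph{On the Christoffel function for the generalized Jacobi measures on a quasidisk}, Constr. Approx. (2017).
\bibitem{Ch} C. Charlier, \emph{Hole probabilities and balayage of measures for planar Coulomb gases}, arXiv:2311.15285.
\bibitem{CL} C. Charlier and J. Lenells, \emph{Balayage of measures: behavior near a corner}, Ann. Fenn. Math. (2025).
\bibitem{CW} J. Cronvall and A. Wennman, \emph{A direct approach to soft and hard edge universality for random normal matrices}, arXiv:2511.18628.
\bibitem{DT} T. Danka and V. Totik, \emph{Christoffel functions with power type weights}, J. Eur. Math. Soc. 20 (2018).
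\bibitem{Dj} M. M. Djrbashian, \emph{Harmonic analysis and boundary value problems in the complex domain}, Birkh\"auser, 1993.
\bibitem{ELW} B. Eichinger, M. Luki\'c and H. Woracek, \emph{Necessary and sufficient conditions for universality limits}, preprint, 2024.
\bibitem{HM} H. Hedenmalm and N. Makarov, \emph{Coulomb gas ensembles and Laplacian growth}, Proc. Lond. Math. Soc. 106 (2013).
\bibitem{Hor} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.
\bibitem{JV} K. Johansson and F. Viklund, \emph{Coulomb gas and the Grunsky operator on a Jordan domain with corners}, arXiv:2309.00308.
\bibitem{LL} E. Levin and D. S. Lubinsky, \emph{Universality limits in the bulk for varying measures}, Adv. Math. 219 (2008).
\bibitem{Lub} D. S. Lubinsky, \emph{Universality type limits for Bergman orthogonal polynomials}, Comput. Methods Funct. Theory 10 (2010).
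\bibitem{NT} B. Nagy and V. Totik, \emph{Sharpening of Hilbert's lemniscate theorem}, J. Anal. Math. 96 (2005).
\bibitem{NIST} F. W. J. Olver et al. (eds.), \emph{NIST handbook of mathematical functions}, Cambridge University Press, 2010.
\bibitem{Pom} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.
\bibitem{Seo} S.-M. Seo, \emph{Edge behavior of two-dimensional Coulomb gases near a hard wall}, Ann. Henri Poincar\'e 23 (2022).
\bibitem{ST} H. Stahl and V. Totik, \emph{General orthogonal polynomials}, Cambridge University Press, 1992.
\bibitem{Sty} N. Stylianopoulos, \emph{Strong asymptotics for Bergman polynomials over domains with corners and applications}, Constr. Approx. 38 (2013).
\bibitem{Sz} G. Szeg\H{o}, \emph{\"Uber einen Satz von A. Markoff}, Math. Z. 23 (1925).
\bibitem{Tot} V. Totik, \emph{Christoffel functions on curves and domains}, Trans. Amer. Math. Soc. 362 (2010).
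\bibitem{TotM} V. Totik, \emph{Asymptotic Markov inequality on Jordan arcs}, Sb. Math. 208 (2017).
\bibitem{Var} T. Varga, \emph{Christoffel functions for doubling measures on quasismooth curves and arcs}, Acta Math. Hungar. 141 (2013).
\bibitem{ZS} K. \.Zyczkowski and H.-J. Sommers, \emph{Truncations of random unitary matrices}, J. Phys. A 33 (2000).
\end{thebibliography}

\end{document}
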